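\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Var{{\bf Var}}
\def\A{{\cal A}}
\def\Law{{\cal L}}
\def\phi{\varphi}
\DeclareMathOperator{\val}{val}

\title{Exponential Parallel Repetition for Playerwise Connected Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Raz's theorem says that if two players cannot win a game with certainty, then their chance of winning $n$ copies of it in parallel is exponentially small in $n$. Whether the same holds for $k \geq 3$ players is a long-standing question. For the playerwise connected games of Girish, Holmgren, Mittal, Raz and Zhan, the known bound is $n^{-c}$.

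We prove exponential decay for every playerwise connected game. More generally, we prove it under either of the following conditions:
\begin{itemize}
\item The players can be ordered so that each of the first $k-2$ is connected to the players who come later. For three players, one connected player is enough.
\item In each round one player receives the question $1$ and the others receive $0$.
\end{itemize}
It follows that the repeated value decays exponentially for every three-player game with binary questions and value below $1$, except possibly when the questions have the support of the GHZ game. In all these cases we also prove a concentration bound for the number of rounds won.

The proof resembles that of Mossel's quantitative Arrow theorem, where functions of correlated inputs are separated from each other one at a time by a two-function inequality. Our main new ingredient is a two-function inequality that remains useful after conditioning on an event of exponentially small probability.
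\end{abstract}

\section{Introduction}

\subsection{Background on Parallel Repetition}
A {\em game} $G$ with $k \geq 2$ players consists of:
\begin{itemize}
\item A distribution $\mu$ on {\em questions} $x = (x^1,\ldots,x^k)$, with finite support $\Omega$.
\item A finite set $\A$ of {\em answers}, with $|\A| \geq 2$.
\item A {\em predicate} $V : \Omega \times \A^k \to \{0,1\}$.
\end{itemize}
A referee draws $x$ from $\mu$. Player $j$ sees only $x^j$ and replies with $a^j \in \A$. The players win if $V(x,a) = 1$. The {\em value} $\val(G)$ is the largest possible probability of winning. Shared randomness does not increase it.

In the repeated game $G^n$ the referee draws $n$ independent questions, one for each {\em round}. Each player sees its part of all $n$ questions before giving any answer, and the players win if they win every round. Raz~\cite{Raz} proved:

\begin{Theorem}
If $G$ has two players and $\val(G) < 1$, then there is a $c > 0$ such that $\val(G^n) \leq e^{-cn}$ for all $n$.
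\end{Theorem}

With more players, Verbitsky~\cite{Verbitsky} showed that $\val(G^n) \to 0$, at the very slow rate given by the density Hales--Jewett theorem. Exponential decay is known only for special classes of games. Two prominent classes for which it has been open are the playerwise connected games and the three-player games with binary questions. For both, the best general bound we know of is $n^{-c}$~\cite{GHMRZ,GMRZ}. This paper settles the first class, and settles the second apart from one support.

\subsection{Notation and Quantitative Setup}
The questions in $G^n$ are $X = (X_1,\ldots,X_n) \in \Omega^n$. Subscripts refer to rounds and superscripts to players, and either may be a set. A strategy is a list of functions $f^1,\ldots,f^k$, and the answers of player $j$ are $A^j = f^j(X^j) \in \A^n$. The number of rounds won is
\[
N = \sum_{t=1}^n V(X_t,A_t).
\]

Let $U,W$ be disjoint non-empty sets of players. We form a bipartite graph $\Gamma(U,W)$. Its vertices on one side are the values of $x^U$, those on the other side are the values of $x^W$, and its edges are the pairs $(x^U,x^W)$ with $x \in \Omega$.
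\begin{itemize}
\item We say that $U$ is {\em connected to} $W$ if $\Gamma(U,W)$ is connected. In that case $U$ is also connected to every non-empty subset of $W$.
\item The game is {\em playerwise connected}~\cite{GHMRZ} if every player is connected to the set of all the other players.
\end{itemize}

\subsection{Main Result}
\begin{Theorem} \label{thm:main}
Let $G$ be a game in which, for every $1 \leq j \leq k-2$, player $j$ is connected to $\{j+1,\ldots,k\}$. Then for every $0 < \gamma \leq 1$ there is a $c > 0$ such that, for all $n$ and all strategies,
\begin{equation} \label{eq:main}
\P\big[N \geq (\val(G) + \gamma) n\big] \leq 3 e^{-cn}.
\end{equation}
One can take
\begin{equation} \label{eq:c}
c = \exp\big(-C \gamma^{-3} \log^2 |\A|\big),
\end{equation}
where $C$ depends only on $\mu$.
\end{Theorem}

\begin{Corollary} \label{cor:main}
If $G$ is playerwise connected and $\val(G) < 1$, then there is a $c > 0$ such that $\val(G^n) \leq e^{-cn}$ for all $n$.
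\end{Corollary}

\begin{proof}
Theorem~\ref{thm:main} applies to $G$. Take $\gamma = 1 - \val(G)$. Playing $r$ copies of $G^n$ separately gives $\val(G^n)^r \leq \val(G^{nr}) \leq 3e^{-cnr}$. Take $r$-th roots and let $r \to \infty$.
\end{proof}

The same argument gives $\val(G^n) \leq e^{-cn}$ for every game of value below $1$ that satisfies~(\ref{eq:main}).

\begin{Remark}
The hypothesis of Theorem~\ref{thm:main} is strictly weaker than playerwise connectivity. Take the AND support $\Omega = \{000,100,010,111\}$. Player $1$ is connected to the other two, so the theorem applies. Player $3$ is not, since $x^3$ is determined by $x^1$ and $x^2$.
\end{Remark}

\subsection{Games with Binary Questions}
The method also applies to some games in which no player is connected to the rest. Let $e_1,\ldots,e_k$ be the vectors of weight one in $\{0,1\}^k$.

\begin{Theorem} \label{thm:weight}
The conclusion of Theorem~\ref{thm:main} holds for every game with $k \geq 3$ and $\Omega = \{e_1,\ldots,e_k\}$.
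\end{Theorem}

For $k=3$ this support is familiar from voting. Up to exchanging $0$ and $1$, it lists the pairwise preferences of the three rankings in Condorcet's paradox.

Say that $\Omega \subset \{0,1\}^3$ is a {\em GHZ support} if it consists of all four vectors of even weight or all four vectors of odd weight.

\begin{Theorem} \label{thm:binary}
The conclusion of Theorem~\ref{thm:main} holds for every three-player game whose support $\Omega \subset \{0,1\}^3$ is not a GHZ support. The distribution on $\Omega$, the answer set and the predicate are arbitrary.
\end{Theorem}

Our method does not cover GHZ supports. For a game with such a support and value below $1$, Liu, Lovett and Mittal~\cite{LLM} proved that $\val(G^n) \leq \exp(-n^c)$ for some $c>0$ and all large $n$. Combined with Theorem~\ref{thm:binary}, this gives the bound $\exp(-n^c)$, in place of $n^{-c}$, for all three-player games with binary questions and value below $1$.

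\subsection{Related Work}
Dinur, Harsha, Venkat and Yuen~\cite{DHVY} proved exponential decay when any two points of $\Omega$ are joined by a path in $\Omega$ that changes the question of one player at a time. Such games are playerwise connected, but the converse fails.

The results closest to ours are those of Girish, Holmgren, Mittal, Raz and Zhan~\cite{GHMRZ} and of Girish, Mittal, Raz and Zhan~\cite{GMRZ}. They compare with ours as follows.
\begin{itemize}
\item For playerwise connected games and for the AND support, \cite{GHMRZ} obtains $n^{-c}$. Theorem~\ref{thm:main} gives $e^{-cn}$.
\item For three players and questions of weight one, \cite{GHMRZ} obtains exponential decay for one game, the anti-correlation game, and \cite{GMRZ} obtains $n^{-c}$ for every predicate. Theorem~\ref{thm:weight} gives $e^{-cn}$ for every predicate and any number of players.
\end{itemize}

Exponential decay is also known for the GHZ game itself~\cite{BKM} and for a large class of three-player XOR games~\cite{BBKLM}. Those proofs rely on the form of the predicate. Bhangale, Braverman, Khot, Liu, Minzer and Mittal~\cite{BBKLMM} obtain bounds of iterated logarithmic type for a broad class that includes all pairwise connected three-player games. Like us, they first simplify the strategies by random restrictions. Their class contains games that we do not treat.

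Several of our tools are standard. The use of relative entropy to show that a typical round is barely affected by conditioning is due to Raz~\cite{Raz}; see also~\cite{Holenstein}, and~\cite{Rao} for the two-player concentration bound. Lemma~\ref{lem:one} is a strong data processing inequality of the type studied by Ahlswede and G\'acs~\cite{AG}. The round-by-round comparison of a noisy channel with an erasure channel in Section~\ref{sec:two} is modeled on Polyanskiy and Wu~\cite{PW}. Conditioning on a random sample of the answers until their entropy stabilizes is the pinning method of~\cite{Montanari,RT}.

\subsection{Proof Ideas}
In Mossel's quantitative Arrow theorem~\cite{Mossel}, three functions receive correlated strings, and one must show that a forbidden triple of values occurs. The key idea is to separate the functions using an inequality for two of them. By Borell's inverse hypercontractivity~\cite{Borell}, two events that are likely enough separately also occur together, provided the correlation between their inputs is bounded away from $1$. One of the events may involve several functions, so the step can be repeated. In the Gaussian part of~\cite{Mossel} it is applied first to two functions, and then to the third against that pair.

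Our proof has a similar structure, with players in place of functions and rounds in place of voters. The statement that $U$ is connected to $W$ means exactly that the maximal correlation of $x^U$ and $x^W$ is below $1$. Borell's inequality itself is not available, for two reasons. The supports have holes: for the AND support, the events $X_1^1 = 0$ and $X_1^3 = 1$ never occur together. Also, we must work conditionally on the players doing well, which is an exponentially unlikely event. The proof supplies a substitute in three steps.

\begin{itemize}
\item Reveal the questions of all rounds except for a random fraction $\theta$. Let $F$ be a function of $X^U$, where $U$ is connected to $W$. We show that $X^W$ tells us no more about $F$ than we would learn by reducing $\theta$ to $\beta\theta$, for a constant $\beta>0$. The conditioning costs only an additive error, proportional to the logarithm of the inverse of its probability.

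\item We take $F$ to be a long list of answers, so that this error is negligible per answer. The entropy of one answer is bounded, so it cannot drop much at each of many scales. At a scale where it is stable, the answers of $U$ and $W$ in a typical round are nearly independent. Thus answers that are likely separately occur together.

\item We separate player $1$ from the later players, then player $2$, and so on. The players can then imitate a typical round of $G^n$ in the single game $G$, using the revealed information as shared randomness. They would win with probability above $\val(G)$, a contradiction.
\end{itemize}

Section~\ref{sec:pre} contains preliminaries. The three steps are carried out in Sections~\ref{sec:two}, \ref{sec:round} and~\ref{sec:main}. Theorems~\ref{thm:weight} and~\ref{thm:binary} are proved in Section~\ref{sec:binary}.

\section{Preliminaries} \label{sec:pre}

\subsection{Some Notation}
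Logarithms are natural, and all random variables take finitely many values. We write $H$ for entropy, $I$ for mutual information, $D(\cdot\|\cdot)$ for relative entropy, and $\Law(\cdot\,|\,T)$ for a conditional law. Let $Z_1,\ldots,Z_r$ be random variables and let $q_1,\ldots,q_r$ be laws depending on $T$. Expanding the logarithm gives
\begin{equation} \label{eq:product}
\E D\Big(\Law(Z_1,\ldots,Z_r | T) \,\Big\|\, \bigotimes_b q_b\Big)
= \sum_{b<r} I(Z_b ; Z_{b+1},\ldots,Z_r | T) + \sum_{b \leq r} \E D\big(\Law(Z_b|T) \,\|\, q_b\big).
\end{equation}

In Sections~\ref{sec:pre}--\ref{sec:round}, $X$ is a random element of $\Omega^n$ with an arbitrary law $\pi$ satisfying
\[
D(\pi \,\|\, \mu^n) \leq K .
\]
A strategy is fixed, so that $A^j$ is a function of $X^j$.

For a function $g$ on $\Omega$ we write $g(X) = (g(X_1),\ldots,g(X_n))$. For disjoint non-empty $U,W$, let $\kappa(x) = \kappa_{U,W}(x)$ be the component of $\Gamma(U,W)$ that contains the edge $(x^U,x^W)$. It is a function of $x^U$ alone, and also of $x^W$ alone. It is constant when $U$ is connected to $W$.

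\subsection{The Divergence of One Round}
For a function $g$ on $\Omega$, a round $t$ and a random variable $T$, define
\[
D_g(t \,|\, T) = \E\, D\Big( \Law\big(X_t \,|\, g(X_t), T\big) \,\Big\|\, \mu\big(\cdot \,|\, g = g(X_t)\big) \Big).
\]
We write $D_U$ when $g(x) = x^U$. This quantity is non-negative. It equals $-H(X_t | g(X_t),T)$ plus a term that does not depend on $T$. Therefore
\begin{equation} \label{eq:mono}
D_g(t \,|\, T,T') = D_g(t \,|\, T) + I\big(T' ; X_t \,|\, g(X_t), T\big).
\end{equation}
In particular, further conditioning can only increase it.

\begin{Lemma} \label{lem:chain}
Let $B$ be a random variable with at most $e^b$ values. For every $g$ and every fixed $J \subset [n]$,
\[
\sum_{t \in J} D_g\big(t \,|\, B,\, g(X),\, X_{J^c},\, X_{J \cap [t-1]}\big) \leq K + b.
\]
\end{Lemma}

\begin{proof}
We have $\E D(\Law(X|B) \| \mu^n) = D(\pi\|\mu^n) + I(X;B) \leq K+b$. Expand the left side by the chain rule. First reveal $(g(X), X_{J^c})$, and then reveal the $X_t$, $t \in J$, in increasing order. Under $\mu^n$, the law of $X_t$ given what precedes it is $\mu(\cdot \,|\, g = g(X_t))$. Dropping the first term of the expansion leaves the stated sum.
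\end{proof}

\subsection{The Correlation Between $x^U$ and $x^W$}
Fix a component of $\Gamma(U,W)$. Let $\nu$ be the law of $(Y,Z) = (x^U,x^W)$ under $\mu$, conditioned on this component. For a probability measure $p$ on the edges of the component, write $d = D(p\|\nu)$. Write $d_Y,d_Z$ for the relative entropies of the marginals, and $d_{Z|Y},d_{Y|Z}$ for the conditional relative entropies. The chain rule reads
\begin{equation} \label{eq:split}
d = d_Y + d_{Z|Y} = d_Z + d_{Y|Z}.
\end{equation}

\begin{Lemma} \label{lem:one}
There is a $\beta \in (0,1/2]$, depending only on $\mu$, such that for all $U,W$, all components and all $p$,
\[
d_Z \leq (1-\beta)\, d_Y + 2\, d_{Z|Y}.
\]
\end{Lemma}

\begin{proof}
Expectations in this proof are under $\nu$. The component is connected, so the quadratic form
\[
{\cal E}(h) = \E \Var(h|Y) + \E \Var(h|Z)
\]
vanishes only on constants. Hence $\Var(h) \leq C_1 {\cal E}(h)$ for all $h$, with some constant $C_1>0$.

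If $h \geq 0$ and $\E h^2 = 1$, then Jensen's inequality gives
\[
\E[h^2 \log h^2] \geq -2 \log \E h \geq 2(1 - \E h) \geq 1 - (\E h)^2 = \Var(h).
\]
Now take $h = \sqrt{p/\nu}$. We apply the last inequality, after rescaling, conditionally on $Y$ and conditionally on $Z$. This gives ${\cal E}(h) \leq d_{Z|Y} + d_{Y|Z}$.

Let $\nu_0$ be the smallest atom of $\nu$. Then $(1+h)^2 \leq 4/\nu_0$, and $\E(h-1)^2 = 2(1-\E h) \leq 2\Var(h)$. Therefore
\[
d \leq \E (h^2-1)^2 \leq \frac{8}{\nu_0} \Var(h) \leq \frac{8C_1}{\nu_0} \big(d_{Z|Y} + d_{Y|Z}\big).
\]
There are finitely many pairs $U,W$ and components. So a single $\beta \in (0,1/2]$ satisfies $\beta d \leq d_{Z|Y} + d_{Y|Z}$ for all of them. By~(\ref{eq:split}) we get
\[
d_Z \leq (1-\beta) d + d_{Z|Y} \leq (1-\beta) d_Y + 2 d_{Z|Y}. \qedhere
\]
\end{proof}

This value of $\beta$ is fixed from now on. We use the lemma in the following form.

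\begin{Lemma} \label{lem:sdpi}
Let $\kappa = \kappa_{U,W}$. Let $F,T$ be random variables such that $T$ determines $\kappa(X_t)$. Then
\[
I(F ; X_t^W | T) \leq (1-\beta)\, I(F ; X_t | T) + D_\kappa(t \,|\, T) + 2 D_U(t \,|\, T,F).
\]
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:one} to $p = \Law(X_t^U,X_t^W \,|\, T,F)$, which is supported on the component $\kappa(X_t)$, and average over $(T,F)$. The reference law $\nu$ depends only on $T$, so $I(F;X_t^W|T) \leq \E\, d_Z$. Relative entropy decreases under projections. Together with~(\ref{eq:mono}), this gives
\[
\E\, d_Y \leq D_\kappa(t \,|\, T,F) = D_\kappa(t \,|\, T) + I(F;X_t|T),
\qquad
\E\, d_{Z|Y} \leq D_U(t \,|\, T,F).
\]
Combining these bounds proves the lemma.
\end{proof}

\section{Two Sets of Players} \label{sec:two}
Let $J_\theta \subset [n]$ contain each round independently with probability $\theta$, independently of all other variables. We regard these rounds as hidden, and write
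\[
R_\theta = \big(J_\theta,\, X_{J_\theta^c}\big)
\]
for what is revealed. The next result is our two-function inequality.

\begin{Proposition} \label{prop:two}
Let $U,W$ be disjoint non-empty sets of players, and let $0 < \theta < 1$. Let $F$ be a function of $X^U$, and let $B$ be a random variable with at most $e^b$ values. Put $Q = (B, \kappa_{U,W}(X))$. Then
\[
I(F ; X^W \,|\, Q,R_\theta) \leq H(F \,|\, Q,R_\theta) - H(F \,|\, Q,R_{\beta\theta}) + \frac{3(K+b)}{\beta}.
\]
\end{Proposition}

\begin{proof}
By the definition of mutual information, the claim is equivalent to
\begin{equation} \label{eq:goal}
H(F \,|\, Q,R_{\beta\theta}) - H(F \,|\, Q,R_\theta,X^W) \leq \frac{3(K+b)}{\beta}.
\end{equation}
Take $J = J_\theta$ and $J' = J_{\beta\theta}$ to be independent, and define
\[
O_t = \begin{cases} (1,X_t^W) & t \in J,\\ (0,X_t) & t \notin J, \end{cases}
\qquad
O'_t = \begin{cases} \ast & t \in J',\\ X_t & t \notin J'. \end{cases}
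\]
The sequence $(O_t)_t$ carries the same information as $(R_\theta,X^W)$, and $(O'_t)_t$ carries the same information as $R_{\beta\theta}$. We pass from one to the other a round at a time. Let
\[
T_t = (Q,\, O_1,\ldots,O_{t-1},\, O'_{t+1},\ldots,O'_n).
\]
The events $t \in J$ and $t \in J'$ are independent of $(X,T_t)$. Hence
\begin{align*}
H(F | T_t,O_t) &= H(F|T_t) - (1-\theta) I(F;X_t|T_t) - \theta I(F;X_t^W|T_t),\\
H(F | T_t,O'_t) &= H(F|T_t) - (1-\beta\theta) I(F;X_t|T_t).
\end{align*}
Subtracting and applying Lemma~\ref{lem:sdpi}, we obtain
\begin{align}
H(F|T_t,O'_t) - H(F|T_t,O_t)
&= \theta \big[ I(F;X_t^W|T_t) - (1-\beta) I(F;X_t|T_t) \big] \nonumber\\
&\leq \theta \big[ D_\kappa(t \,|\, T_t) + 2 D_U(t \,|\, T_t,F) \big]. \label{eq:step}
\end{align}
The pairs $(T_t,O_t)$ and $(T_{t+1},O'_{t+1})$ consist of the same variables. So the left side of~(\ref{eq:step}), summed over $t$, telescopes to the left side of~(\ref{eq:goal}).

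It remains to sum the right side. Let $g$ be either $\kappa$ or the map $x \mapsto x^U$, and put
\[
\varepsilon_g(t) = \E_{J'}\, D_g\big(t \,|\, B,\, g(X),\, X_{[t-1]},\, X_{\{t+1,\ldots,n\} \setminus J'}\big),
\]
where $J'$ is held fixed inside the expectation. Once $J$ and $J'$ are fixed, $T_t$ is a function of the variables listed here with $g = \kappa$. Likewise $(T_t,F)$ is a function of the variables listed with $g(x) = x^U$, because $F$ and $\kappa(X)$ are functions of $X^U$. By~(\ref{eq:mono}),
\[
D_\kappa(t \,|\, T_t) \leq \varepsilon_\kappa(t), \qquad D_U(t \,|\, T_t,F) \leq \varepsilon_U(t).
\]
The event $t \in J'$ has probability $\beta\theta$ and is independent of $J' \cap \{t+1,\ldots,n\}$. Therefore
\[
\beta\theta \sum_{t=1}^n \varepsilon_g(t)
= \E_{J'} \sum_{t \in J'} D_g\big(t \,|\, B,\, g(X),\, X_{(J')^c},\, X_{J' \cap [t-1]}\big) \leq K+b,
\]
by Lemma~\ref{lem:chain}. The right side of~(\ref{eq:step}) thus sums to at most $3(K+b)/\beta$.
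\end{proof}

\section{A Typical Round} \label{sec:round}
The error term in Proposition~\ref{prop:two} is too large to say anything about one answer. We therefore apply the proposition to many answers at once, and then return to a single round.

\subsection{From Many Answers to One}
Let $i,i_1,i_2,\ldots$ be independent uniform elements of $[n]$, independent of $X$ and of the hidden sets. Put
\[
B_s = (i_1,A_{i_1},\ldots,i_s,A_{i_s}), \qquad L = k \log |\A| .
\]
Note that $L > 1$. When the indices are fixed, $B_s$ takes at most $e^{sL}$ values.

Fix $U,W$ and let $\kappa = \kappa_{U,W}$. For a set $P$ of players define
\[
\phi^P(\theta,s) = H\big(A_i^P \,|\, i,\, B_s,\, \kappa(X),\, R_\theta\big).
\]
This number lies in $[0,L]$ and is non-increasing in $s$. It is non-decreasing in $\theta$, as one sees by coupling the sets $J_\theta$ so that they are nested.

\begin{Lemma} \label{lem:block}
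Let $0<\theta<1$ and $s < s'$, and put $\Delta^P = \phi^P(\theta,s) - \phi^P(\beta\theta,s')$. Then
\[
I\big(A_i^U ; A_i^W \,|\, i,B_s,\kappa(X),R_\theta\big) \leq 2\Delta^U + \Delta^W + \frac{3(K+sL)}{\beta(s'-s)}.
\]
\end{Lemma}

\begin{proof}
Let $m = s'-s$, and set
\[
F^P = (A^P_{i_{s+1}},\ldots,A^P_{i_{s'}}), \qquad Q = (i_{s+1},\ldots,i_{s'},\, B_s,\, \kappa(X)).
\]
For every $\theta' \in (0,1)$ we have
\begin{equation} \label{eq:sandwich}
m\, \phi^P(\theta',s') \leq H(F^P \,|\, Q,R_{\theta'}) \leq m\, \phi^P(\theta',s).
\end{equation}
The upper bound is subadditivity of entropy. For the lower bound, expand by the chain rule. The term of $A^P_{i_r}$ only decreases if we condition on all of $B_{r-1}$, so it is at least $\phi^P(\theta',r-1) \geq \phi^P(\theta',s')$.

By~(\ref{eq:sandwich}),
\[
I(F^U;F^W \,|\, Q,R_\theta) \geq m \big[ \phi^U(\theta,s') + \phi^W(\theta,s') - \phi^{U \cup W}(\theta,s) \big].
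\]
On the other hand, once the indices are fixed, $F^U$ is a function of $X^U$ and $F^W$ is a function of $X^W$. Apply Proposition~\ref{prop:two} with $b = sL$, average over the indices, and use~(\ref{eq:sandwich}) again. This gives
\[
I(F^U;F^W \,|\, Q,R_\theta) \leq I(F^U;X^W \,|\, Q,R_\theta) \leq m \Delta^U + \frac{3(K+sL)}{\beta}.
\]
The quantity to be bounded is $\phi^U(\theta,s) + \phi^W(\theta,s) - \phi^{U\cup W}(\theta,s)$. By monotonicity in $\theta$, we have $\phi^P(\theta,s) \leq \phi^P(\theta,s') + \Delta^P$. Using this for $P=U$ and $P=W$, and comparing the last two displays, proves the lemma.
\end{proof}

\subsection{Choosing the Scale}
For $0 < \eta < 1$ define
\begin{equation} \label{eq:param}
M = \Big\lceil \frac{2 \cdot 3^{k+1} L}{\eta} \Big\rceil, \qquad
q = 1 + \Big\lceil \frac{12L}{\beta\eta} \Big\rceil, \qquad
c(\eta) = \frac{\eta}{2L} \Big(\frac{\beta}{q}\Big)^M .
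\end{equation}

\begin{Theorem} \label{thm:round}
Suppose that $K+1 \leq c(\eta) n$. Let $i$ be a uniform round, independent of $X$. There is a random variable $\lambda$, which determines $i$, with the following properties.
\begin{enumerate}
\item[(a)] $\E D(\Law(X_i|\lambda) \,\|\, \mu) \leq \eta$.
\item[(b)] $I(A_i^j ; X_i \,|\, \lambda,Q,X_i^j) \leq \eta$ for every player $j$ and every function $Q$ of $X^j$.
\item[(c)] $I(\kappa(X) ; X_i \,|\, \lambda,\kappa(X_i)) \leq \eta$ for every $\kappa = \kappa_{U,W}$.
\item[(d)] $I(A_i^U ; A_i^W \,|\, \lambda,X_i,\kappa_{U,W}(X)) \leq 2\eta$ for all disjoint non-empty $U,W$.
\end{enumerate}
\end{Theorem}

When $U$ is connected to $W$, the variable $\kappa_{U,W}(X)$ is constant. Property (d) then says that the answers of $U$ and $W$ are nearly independent given $\lambda$ and the question. It plays the role that inverse hypercontractivity plays in~\cite{Mossel}.

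\begin{proof}
For $0 \leq \ell \leq M$ let $\theta_\ell = \beta^{\ell+1}$ and $s_\ell = (\lfloor K \rfloor + 1) q^\ell$. Then $K \leq s_\ell L$.

For $\ell<M$, apply Lemma~\ref{lem:block} with $\theta = \theta_\ell$, $s = s_\ell$ and $s' = s_{\ell+1}$. Its last term is at most $6L/(\beta(q-1)) \leq \eta/2$. For a given pair $U,W$ and a given $P$, the numbers
\[
\Delta^P_\ell = \phi^P(\theta_\ell,s_\ell) - \phi^P(\theta_{\ell+1},s_{\ell+1})
\]
are non-negative, and their sum over $\ell$ is at most $L$. There are at most $3^k$ pairs. Hence for some $\ell < M$, the sum of $2\Delta^U_\ell + \Delta^W_\ell$ over all pairs is at most $3^{k+1}L/M \leq \eta/2$. Fix this $\ell$ and write $\theta = \theta_\ell$, $s = s_\ell$. For all $U,W$ we now have
\begin{equation} \label{eq:indep}
I\big(A_i^U;A_i^W \,|\, i,B_s,\kappa_{U,W}(X),R_\theta\big) \leq \eta.
\end{equation}

We hide round $i$ as well. That is, we put
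\[
J = J_\theta \cup \{i\}, \qquad \lambda = (i,\, J,\, X_{J^c},\, B_s).
\]

To prove (d), note that $(\lambda,X_i)$ carries the same information as $(i, J_0, X_{J_0^c}, B_s)$, where $J_0 = J \setminus \{i\}$. The pair $(i,J_0)$ has the law of $(i,J_\theta)$ conditioned on $i \notin J_\theta$. This event has probability $1-\theta \geq 1/2$, is independent of $(X,B_s)$, and is determined by the conditioning variables in~(\ref{eq:indep}). Conditional mutual information is an average of non-negative terms, so (d) follows from~(\ref{eq:indep}).

For the other properties, observe that for $t \in S \subset [n]$,
\[
\P[i = t,\, J = S] = \frac{\P[J_\theta = S]}{\theta n}.
\]
Fix $i_1,\ldots,i_s$, apply Lemma~\ref{lem:chain} and~(\ref{eq:mono}), and then average. For every function $g$ on $\Omega$ we get
\begin{equation} \label{eq:fresh}
D_g\big(i \,|\, \lambda,g(X)\big) \leq \frac{K+sL}{\theta n} \leq \frac{2L(K+1)}{n} \Big(\frac{q}{\beta}\Big)^M \leq \eta.
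\end{equation}
Here the left side is defined as before, with $X_i$ in place of $X_t$.

Taking $g$ constant gives (a). Taking $g = \kappa$ and using~(\ref{eq:mono}) gives (c). Finally, $A_i^j$ is a function of $i$ and $X^j$. So by~(\ref{eq:mono}) the quantity in (b) is at most
\[
I(X^j;X_i \,|\, \lambda,Q,X_i^j) \leq D_{\{j\}}(i \,|\, \lambda,X^j),
\]
which is at most $\eta$ by~(\ref{eq:fresh}).
\end{proof}

\section{Proof of the Main Result} \label{sec:main}
We start with a reduction that is also used in the next section. Set
\[
\eta = \frac{\gamma^2}{2k^2}.
\]
By~(\ref{eq:param}), $c(\eta)$ is at least the number in~(\ref{eq:c}) for a suitable $C = C(\mu)$. Suppose that for some $n$ and some strategy, the event $N \geq (\val(G)+\gamma)n$ has probability $e^{-K} > 3e^{-c(\eta)n}$. Let $\pi$ be $\mu^n$ conditioned on this event. Then $D(\pi\|\mu^n) = K$ and $K+1 \leq c(\eta)n$, so Theorem~\ref{thm:round} applies. Since $i$ is uniform and independent of $X$,
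\begin{equation} \label{eq:win}
\E\, V(X_i,A_i) \geq \val(G) + \gamma.
\end{equation}
By Pinsker's inequality, two laws with relative entropy at most $3k^2\eta$ are at total variation distance at most
\begin{equation} \label{eq:pinsker}
\sqrt{3k^2\eta/2} < \gamma.
\end{equation}
We will get a contradiction by imitating round $i$ to this accuracy in the game $G$. In the strategies below, a conditional law given an event of probability zero may be chosen arbitrarily.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa = \kappa_{\{k-1\},\{k\}}$ and $Q = \kappa(X)$. Then $Q$ is a function of $X^{k-1}$, and also of $X^k$.

The players share a sample of $\lambda$. They also share, for every component $u$ of $\Gamma(\{k-1\},\{k\})$, a sample $Q_u$ from $\Law(Q \,|\, \lambda, \kappa(X_i) = u)$. Given an independent question $x \sim \mu$, they answer as follows, using independent private randomness.
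\begin{itemize}
\item Each player $j \leq k-2$ samples $a^j$ from $\Law(A_i^j \,|\, \lambda, X_i^j = x^j)$.
\item Each player $j \in \{k-1,k\}$ computes $u = \kappa(x)$ from $x^j$, and samples $a^j$ from $\Law(A_i^j \,|\, \lambda, Q = Q_u, X_i^j = x^j)$.
\end{itemize}
This is a legal strategy, so $\E V(x,a) \leq \val(G)$.

We bound the relative entropy of the law of $(\lambda,X_i,A_i)$ with respect to that of $(\lambda,x,a)$. By (a), the first two entries contribute at most $\eta$. Given $(\lambda,x)$, the law of $a$ is a product over the blocks $\{1\},\ldots,\{k-2\},\{k-1,k\}$. So we may use~(\ref{eq:product}) with $T = (\lambda,X_i)$.

A block $\{j\}$ with $j \leq k-2$ contributes
\[
I\big(A_i^j ; A_i^{\{j+1,\ldots,k\}} \,|\, \lambda,X_i\big) + I\big(A_i^j ; X_i \,|\, \lambda,X_i^j\big) \leq 3\eta.
\]
Here we used (d), which has no extra conditioning because $j$ is connected to $\{j+1,\ldots,k\}$, and (b) with a constant function.

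The contribution of the last block can only grow if we adjoin $Q$ to the answers on one side and $Q_{\kappa(x)}$ on the other. By the chain rule and~(\ref{eq:product}), it is therefore at most
\[
I(Q;X_i \,|\, \lambda,\kappa(X_i)) + I(A_i^{k-1};A_i^k \,|\, \lambda,X_i,Q) + \sum_{j=k-1}^{k} I(A_i^j;X_i \,|\, \lambda,Q,X_i^j).
\]
By (c), (d) and (b), this is at most $5\eta$.

The total is at most $\eta + 3(k-2)\eta + 5\eta = 3k\eta$. Now~(\ref{eq:win}) and~(\ref{eq:pinsker}) give $\E V(x,a) > \val(G)$, a contradiction.
\end{proof}

\section{Binary Questions} \label{sec:binary}

\subsection{Questions of Weight One}
When $\Omega = \{e_1,\ldots,e_k\}$, each question is determined by the other $k-1$, so we cannot separate all the players. However, any $k-1$ of them can be separated. This is enough, because the player who receives $1$ knows the whole question.

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
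Keep the setup of Section~\ref{sec:main}, and let $P_l = [k] \setminus \{l\}$. If $j \in P_l$ and $W$ is a non-empty subset of $P_l \setminus \{j\}$, then $j$ is connected to $W$. Indeed, the questions $e_l$ and $e_j$ show that the vertex $x^W = 0$ is adjacent to both values of $x^j$.

The players share a sample of $\lambda$ and samples $\alpha^1,\ldots,\alpha^k$. Given $\lambda$, these are independent, and $\alpha^j$ has law $\Law(A_i^j \,|\, \lambda,X_i^j = 0)$. A player $j$ who receives $0$ answers $\alpha^j$. A player $l$ who receives $1$ knows that $x = e_l$ and knows all the other answers, and gives a best reply to them. On the question $e_l$ the players thus score
\[
V^*(e_l,\alpha^{P_l}) = \max_{a^l \in \A} V\big(e_l,(\alpha^{P_l},a^l)\big).
\]
Write $l(x)$ for the position of the $1$ in $x$. Since this strategy is legal, and by~(\ref{eq:win}),
\begin{equation} \label{eq:gap}
\E V^*\big(x,\alpha^{P_{l(x)}}\big) \leq \val(G), \qquad
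\E V^*\big(X_i,A_i^{P_{l(X_i)}}\big) \geq \val(G) + \gamma.
\end{equation}

For each fixed $l$, the identity~(\ref{eq:product}) and properties (d) and (b) give
\[
\E D\Big( \Law(A_i^{P_l} \,|\, \lambda,X_i) \,\Big\|\, \bigotimes_{j \in P_l} \Law(A_i^j \,|\, \lambda,X_i^j) \Big) \leq 2(k-2)\eta + (k-1)\eta.
\]
The integrand is non-negative, so the same bound holds for the part of the expectation on which $X_i = e_l$. On that event the product law is the law of $\alpha^{P_l}$ given $\lambda$.

Sum over $l$ and add the bound in (a). The relative entropy of the law of $(\lambda,X_i,A_i^{P_{l(X_i)}})$ with respect to that of $(\lambda,x,\alpha^{P_{l(x)}})$ is then at most $\eta + k(3k-5)\eta \leq 3k^2\eta$. By~(\ref{eq:pinsker}), this contradicts~(\ref{eq:gap}).
\end{proof}

\begin{Remark}
Properties (a) and (b) alone would only produce a non-signaling strategy. This cannot suffice: Holmgren and Yang~\cite{HY} gave a game on this support, up to exchanging $0$ and $1$, whose non-signaling value is below $1$ and does not decrease under repetition. The argument needs the independence provided by (d).
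\end{Remark}

\subsection{Three Players}
\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Player $j$ is connected to the other two if $x^j$ is constant on $\Omega$, or if two points of $\Omega$ differ only in coordinate $j$. In either case Theorem~\ref{thm:main} applies after renumbering the players. We may thus assume that no coordinate is constant on $\Omega$ and that no two points of $\Omega$ are adjacent in the cube.

Suppose first that $\Omega$ contains points of both parities. Two such points are antipodal, and every other vertex of the cube is adjacent to one of them. So $\Omega$ consists of these two points, and every player knows the whole question. Then $\val(G)$ is the probability that the question has a winning answer. Hence $N$ is bounded by a binomial variable with parameters $n$ and $\val(G)$, and Hoeffding's inequality gives~(\ref{eq:main}).

Otherwise $\Omega$ lies in one parity class. Two points of the same parity agree in some coordinate, so $|\Omega| \geq 3$. Since $\Omega$ is not a GHZ support, $|\Omega| = 3$. Relabel the questions of each player so that the missing point of the class is $111$. Then $\Omega = \{e_1,e_2,e_3\}$, and Theorem~\ref{thm:weight} applies.
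\end{proof}

\section{Open Problems}
Three questions remain.
\begin{itemize}
\item Does exponential decay hold for every game with a GHZ support and value below $1$? Property (d) makes the three answers nearly pairwise independent. It cannot make them jointly independent, since long parities of the three inputs stay correlated under random restrictions.
\item Can the bounds of~\cite{BBKLMM} for pairwise connected three-player games be made exponential? Theorem~\ref{thm:main} does this whenever one player is connected to the other two.
\item The constant in~(\ref{eq:c}) is small because of the search over scales in Theorem~\ref{thm:round}. Can it be taken polynomial in $\gamma$, as it can for two players?
\end{itemize}

\end{document}
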